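\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,total={7in,9in}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{{\rm X}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mea}{\mathfrak m}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\AVR}{{\sf AVR}}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\d}{{\rm d}}
\newcommand{\fr}{\hfill$\blacksquare$}

\title{Manifolds with positive Ricci curvature and Euclidean volume growth\\ on which harmonic functions of polynomial growth are constant}
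\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge3$ and $v\in(0,1/2)$ we construct a complete metric on $\R^n$ with positive Ricci curvature, quadratic curvature decay and asymptotic volume ratio $v$, on which every harmonic function of polynomial growth is constant. For every $v<1$ we construct such a metric on which the harmonic functions of polynomial growth, of all orders together, form a finite dimensional space. Thus the existence theorem of Ding and the Weyl law of Huang fail without uniqueness of the tangent cone at infinity.

We also identify the mechanism behind existence. In an $\RCD(0,N)$ space with Euclidean volume growth, a spectral gap which is open on all the cross-sections at infinity produces harmonic functions of polynomial growth. For every analytic family of admissible spheres containing a round one, the resulting lower bound on the dimension is attained.

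The main tool is an exact control theorem. It moves the leading term of a decaying harmonic function along any Lipschitz path of eigenfunctions, at an arbitrarily small cost in volume.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

Much of what is known about the large scale geometry of spaces with nonnegative Ricci curvature comes from harmonic functions. Those which decay at infinity give the monotonicity formulas of Colding \cite{C} and of Agostiniani, Fogagnolo and Mazzieri \cite{AFM}, which Gigli and Violo extended to $\RCD(0,N)$ spaces \cite{GV}. These formulas detect conical structure, and in the Ricci-flat case they lead to the uniqueness of smooth tangent cones at infinity \cite{CMuniq}. Those which grow at infinity play the role of polynomials. Colding and Minicozzi proved Yau's conjecture that the harmonic functions of growth at most $d$ form a finite dimensional space \cite{CMharm}, and its dimension is $O(d^{n-1})$ \cite{CMweyl,Li}.

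These are upper bounds, and they do not say whether a nonconstant function of this kind exists. On a paraboloid none does, so the natural assumption is Euclidean volume growth. Then every tangent cone at infinity is a metric cone, and each eigenfunction of its cross-section gives a homogeneous harmonic function. If the tangent cone is unique, Ding \cite{Ding} proved that the manifold carries a nonconstant harmonic function of polynomial growth. In the same situation Huang \cite{Huang} proved that the dimension of those of growth at most $d$ is asymptotic to $2\AVR\, d^{n-1}/(n-1)!$, where $\AVR\in(0,1]$ is the asymptotic volume ratio. Xu \cite{Xu} replaced uniqueness in Ding's theorem by the existence of a growth rate, above the lowest positive one, that occurs on no tangent cone. Existence is also known when $\AVR$ is close to $1$, see \cite{HH}.

Tangent cones at infinity are not unique in general \cite{Per,CN}. The works above therefore leave the following basic question, which to our knowledge has remained open:
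\begin{center}
\emph{does a complete manifold with $\Ric\ge0$ and Euclidean volume growth\\ always carry a nonconstant harmonic function of polynomial growth?}
\end{center}

\bigskip
\textbf{The Liouville theorem}

We show that the answer is negative in every dimension $n\ge3$. Let $\HH(M)$ be the space of all harmonic functions of polynomial growth on $M$, with no bound on the order. Let $D_l$ be the dimension of the space of harmonic polynomials of degree at most $l$ on $\R^n$. For every $v\in(0,1)$ we construct (Theorem \ref{thm:main}) a complete manifold $M=(\R^n,g)$ with $\Ric>0$, quadratic curvature decay and $\AVR=v$, such that
\[
\dim \HH(M)\le D_L,\qquad L\coloneqq\Big\lfloor \frac{v}{1-v}\Big\rfloor .
\]
In particular:
\begin{itemize}
\item if $v<1/2$, every harmonic function of polynomial growth on $M$ is constant;
\item however close $v$ is to $1$, the whole space $\HH(M)$ is finite dimensional, so no lower bound of Weyl type holds.
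\end{itemize}
No singularity is involved. The metric is bi-Lipschitz to the Euclidean one, and all its tangent cones at infinity are cones over smooth spheres with sectional curvature greater than $1$.

\bigskip
\textbf{Spectral gaps}

The examples come from a general principle. Write $0=\lambda_1(Z)<\lambda_2(Z)\le\dots$ for the eigenvalues of a cross-section $Z$. Call the $k$-th gap \emph{open} on a family of cross-sections if $\lambda_k<\lambda_{k+1}$ on each of its members. We prove the following two statements.
\begin{itemize}
\item If the $k$-th gap is open on the cross-sections at infinity of an $\RCD(0,N)$ space $\X$ with Euclidean volume growth, then $\dim\HH(\X)\ge k$ (Theorem \ref{thm:gap}).
\item Take any analytic one-parameter family of metrics on $S^{n-1}$ with constant volume and $\Ric>n-2$, starting from a round one. If its last open gap is the $k$-th, there is a manifold with $\Ric>0$, with cross-sections at infinity in this family, and with $\dim\HH=k$ (Theorem \ref{thm:real}).
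\end{itemize}
The first statement is a modest extension of Xu's theorem and is proved by the same three circles argument. The second is the core of the paper. It says that, for such families, open gaps are the only reason for which harmonic functions of polynomial growth must exist.

\bigskip
\textbf{The construction and related work}

We argue by duality. If the potential of a compactly supported function $f$ decays very fast, then $f$ is almost orthogonal to the harmonic functions of moderate growth. On a conical end the decay of a potential is governed by its leading term, which is an eigenfunction of the cross-section. We show that the leading term can be moved exactly along any Lipschitz path of eigenfunctions, by changing the metric very far out and keeping $\Ric\ge0$ (Theorem \ref{thm:steer}). A step of size $\eps$ costs only $O(\eps^2)$ in volume ratio, so the total cost is as small as we wish. Where two eigenvalues cross, we switch branch, and we return to the initial cross-section with a higher eigenvalue. Iterating makes the decay faster than any given power. We then treat countably many functions $f$ in turn.

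Two ideas have clear predecessors. Slowly varying cross-sections with a fixed volume form are used by Perelman \cite{Per} and by Colding and Naber \cite{CN}. Increasing a decay rate by exchanging two modes is the mechanism of the counterexamples to unique continuation of Pli\'s \cite{Plis} and Miller \cite{Miller}. The closest recent results are the preprints \cite{OA1,OA2}, which disprove Yau's dimension comparison by manifolds having \emph{more} harmonic functions of a given growth than $\R^n$. The example of \cite{OA1} also has nonunique tangent cones.

\bigskip
\textbf{Monotonicity formulas and open questions}

In our examples the Green function with pole at the origin and the electrostatic potentials of the balls centered there are radial. Their monotone quantities coincide with those of a rotationally symmetric manifold with positive sectional curvature (Remark \ref{rmk:radial}). So these quantities cannot decide whether harmonic functions of polynomial growth exist.

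Some upper bound on $v$ is necessary for the Liouville property (Remark \ref{rmk:near1}). We do not know whether $1/2$ is the optimal one, nor whether $D_L$ is the least possible dimension when $v\ge 1/2$.

\bigskip
\textbf{Plan of the paper}

Section \ref{sec:prel} fixes the notation and the class of metrics that we use. Section \ref{sec:gap} proves the lower bound given by an open gap. The control theorem is proved in Section \ref{sec:steer}, and Section \ref{sec:real} deduces from it that the lower bound is attained. In Section \ref{sec:main} we exhibit a family of spheres whose gaps close, and prove the main theorem.

\section{Preliminaries and notations}\label{sec:prel}

\subsection{Tangent cones at infinity}\label{sec:cones}

Let $(\X,\sfd,\mea)$ be an $\RCD(0,N)$ space with $N>2$, and let $x_0\in\X$. It has \emph{Euclidean volume growth} if $\lim_{r\to\infty}r^{-N}\mea(B_r(x_0))>0$. For a manifold of dimension $N=n$, we denote by $\AVR$ this limit divided by the volume of the Euclidean unit ball. We write $\HH(\X)$ for the space of harmonic functions $u$ on $\X$ such that $|u|\le C(1+\sfd(x_0,\cdot))^d$ for some $C,d$ depending on $u$.

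Assume Euclidean volume growth and put $\X_r\coloneqq(\X,r^{-1}\sfd,r^{-N}\mea,x_0)$. We use the following known facts.
\begin{enumerate}
\item The pointed measured Gromov--Hausdorff limits of $\X_{r_i}$, with $r_i\to\infty$, form a compact set. Each is the $N$-cone $C(Z)$ over a compact $\RCD(N-2,N-1)$ space $Z$, called a \emph{cross-section at infinity} \cite{DG,Ket}. The eigenvalues $\lambda_i(Z)$ are continuous on this set \cite{GMS}.
\item A harmonic function on a ball of $C(Z)$ centered at the vertex has an orthogonal expansion $\sum_i a_ir^{\alpha_i}\phi_i$. Here the $\phi_i$ are the eigenfunctions of $Z$, and $\alpha_i\ge0$ solves $\alpha_i(\alpha_i+N-2)=\lambda_i(Z)$.
\item Along a converging sequence of such spaces, harmonic functions on $B_R$ with bounded $L^2$ norm subconverge locally uniformly to a harmonic function. Conversely, let $R'<R$. After passing to a subsequence, every harmonic function on the ball $B_R$ of the limit is the locally uniform limit on $B_{R'}$ of harmonic functions. See \cite{AH}, together with the gradient estimate in \cite{Jiang}.
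\end{enumerate}

\subsection{Admissible metrics}\label{sec:adm}

Let $n\ge3$ and let $\Sigma\coloneqq S^{n-1}$, with unit round metric $g_\Sigma$. Fix a smooth family $(h_t)_{t\in[0,1]}$ of metrics on $\Sigma$ such that
\begin{equation}\label{eq:family}
\text{all the $h_t$ have the same volume form $\mu$},\qquad \Ric_{h_t}>(n-2)h_t,\qquad h_0=c^2g_\Sigma .
\end{equation}
Note that $c<1$. On $\R^n$ we use polar coordinates, we put $s=\log r$, and we denote $\partial_s$ by a dot. We consider metrics
\begin{equation}\label{eq:metric}
g=q^2\,\d r^2+r^2\sigma_s,
\end{equation}
where $q>0$ depends only on $r$ and each $\sigma_s$ is a metric on $\Sigma$ with volume form $\mu$. To measure how far $g$ is from a cone we set, with norms taken with respect to $g_\Sigma$,
\[
e_j(s)\coloneqq\min_t\|\sigma_s-h_t\|_{C^j}+\sum_{i=1}^j\big(\|\partial_s^i\sigma_s\|_{C^j}+|\partial_s^iq|\big).
\]

\begin{lemma}[Ricci curvature]\label{lem:ricci}
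There are $\delta_0,C_0>0$, depending on the family $(h_t)$, with the following property. If at some $s$
\begin{equation}\label{eq:adm}
1\le q<2,\qquad e_2(s)<\delta_0,\qquad \dot q\ge C_0\|\dot\sigma_s\|_{C^1}^2,
\end{equation}
then $\Ric_g\ge0$ on $\{r=e^s\}$. If also $\dot q>0$, then $\Ric_g>0$ there.
\end{lemma}
\begin{proof}
Let $K\coloneqq\frac12\sigma^{-1}\dot\sigma$. It is trace-free, because the volume form does not depend on $s$. The spheres $\{r={\rm const}\}$ are equidistant, with shape operator $(rq)^{-1}({\rm Id}+K)$. Let $\nu$ be their unit normal and $X$ a tangent vector. The Riccati, Codazzi and Gauss equations give
\begin{gather*}
\Ric(\nu,\nu)=\frac{(n-1)\dot q/q-{\rm tr}K^2}{r^2q^2},\qquad \Ric(\nu,X)=\frac{({\rm div}_\sigma K)(X)}{rq},\\
r^2\,\Ric^{\top}=\Ric_\sigma-q^{-2}\big[(n-2-\dot q/q)({\rm Id}+K)+\dot K\big].
\end{gather*}
The last line is the tangential part, written as an endomorphism. By \eqref{eq:family} and compactness, it is bounded below by some $\eps_0>0$ if $\delta_0$ is small. Young's inequality on the mixed term then yields
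\[
r^2\,\Ric(x\nu+X,x\nu+X)\ge\big(c_1\dot q-C_1\|\dot\sigma\|^2_{C^1}\big)x^2+\tfrac{\eps_0}2|X|_g^2,
\]
with $c_1,C_1>0$ depending only on the family. Take $C_0\coloneqq2C_1/c_1$.
\end{proof}

\begin{definition}[Admissible metric]\label{def:adm}
A smooth metric on $\R^n$ of the form \eqref{eq:metric} is \emph{admissible with end $(\bar q,t)$} if:
\begin{enumerate}
\item[a)] for $r\le1$ we have $\sigma_s=h_0$ and $\dot q\ge0$, and $q=c(1-r^2)^{-1/2}$ near $r=0$;
\item[b)] for $r\ge1$ the inequalities \eqref{eq:adm} hold;
\item[c)] for large $r$ the metric is conical, with $q=\bar q$ and $\sigma_s=h_t$.
\end{enumerate}
Let $g,g'$ be admissible. We call $g'$ a \emph{$\delta$-slow modification of $g$ beyond $R$} if there is $R'\ge R$ such that $g$ is conical on $\{r\ge R'\}$, $g'=g$ on $\{r\le R'\}$, and $g'$ satisfies $e_{\lceil1/\delta\rceil}<\delta$ on $\{r\ge R'\}$.
\end{definition}

Near the origin an admissible metric is a round sphere. For $r\le 1$ it is rotationally symmetric, with radial and tangential sectional curvatures
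\begin{equation}\label{eq:rotsym}
\frac{\dot q}{r^2q^3},\qquad \frac{c^{-2}-q^{-2}}{r^2}.
\end{equation}
Hence a) and b) imply that $\Ric\ge0$ everywhere, and that $\Ric>0$ at the origin and wherever $\dot q>0$.

\subsection{Potentials and leading terms}

Let $\dot H^1$ be the completion of $C_c^\infty(\R^n)$ in the norm $\|\nabla u\|_{L^2}$. Let $g$ be a metric with measurable coefficients which is uniformly equivalent to the Euclidean one, and let $f$ be bounded with compact support. By the Sobolev inequality and the Lax--Milgram lemma there is a unique $P_gf\in\dot H^1$ with $-\Delta_gP_gf=f$. We call it the \emph{potential} of $f$. For the metric \eqref{eq:metric} the Dirichlet energy is
\begin{equation}\label{eq:energy}
\int_\R\int_\Sigma e^{(n-2)s}\big(q^{-1}\dot u^2+q|\nabla u|_{\sigma_s}^2\big)\,\d\mu\,\d s .
\end{equation}
On the cone $q^2\d r^2+r^2h_t$ with $q$ constant, an eigenfunction $\phi$ of $h_t$ with eigenvalue $\lambda$ gives the harmonic functions $r^{\alpha}\phi$ and $r^{-\beta}\phi$, where
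\[
\alpha\ge0,\qquad \alpha(\alpha+n-2)=q^2\lambda,\qquad \beta=\alpha+n-2 .
\]

A \emph{source} is a function $f\in C_c^\infty(\{r<1/2\})$ with $\int f\,\d{\rm vol}_g=0$. All our modifications leave the metric on $\{r\le1/2\}$ unchanged, so this notion is not affected by them. If $g$ is admissible with end $(q,t)$ and $f$ is a source, then for large $r$
\begin{equation}\label{eq:expansion}
P_gf=\sum_{\lambda>0}r^{-\beta(\lambda)}\phi_\lambda,\qquad -\Delta_{h_t}\phi_\lambda=\lambda\phi_\lambda .
\end{equation}
The term with $\lambda=0$ is absent because the flux of $P_gf$ at infinity vanishes. We say that $P_gf$ \emph{has leading term $\phi$} if the first nonzero $\phi_\lambda$ is a multiple of $\phi$. In this case $R^{\beta(\lambda)}P_gf(R\,\cdot)$ converges smoothly on annuli to $r^{-\beta(\lambda)}\phi_\lambda$ as $R\to\infty$.

\section{From an open gap to harmonic functions}\label{sec:gap}

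This section proves the following lower bound. The argument is the one of \cite{Ding,Xu}, except that the comparison rate is allowed to vary with the scale.

\begin{theorem}\label{thm:gap}
Let $\X$ be an $\RCD(0,N)$ space, $N>2$, with Euclidean volume growth. Suppose that $\lambda_k(Z)<\lambda_{k+1}(Z)$ for every cross-section at infinity $Z$. Then $\dim\HH(\X)\ge k$.
\end{theorem}
\begin{proof}
Put $x_i(Z)\coloneqq4^{\alpha_i(Z)}$ and $Q(Z)\coloneqq\frac12(x_k(Z)+x_{k+1}(Z))$. The function $Q$ is continuous, is bounded by some $\bar Q$, and differs from every $x_i(Z)$. For $r>0$ choose a tangent cone at infinity $C(Z_r)$ nearest to $\X_r$, and put $Q(r)\coloneqq Q(Z_r)$. If $\X_{r_i}\to C(Z)$, then also $\X_{r_i/2}\to C(Z)$. Hence both $Q(r_i)$ and $Q(r_i/2)$ tend to $Q(Z)$.

Write $I_u(r)\coloneqq r^{-N}\int_{B_r(x_0)}u^2\,\d\mea$. We claim that there is $r_0$ such that, for $r\ge r_0$ and $u$ harmonic on $B_{2r}(x_0)$,
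\begin{equation}\label{eq:three}
I_u(2r)\le Q(r)I_u(r)\quad\Longrightarrow\quad I_u(r)\le Q(r/2)I_u(r/2).
\end{equation}
Suppose that this fails for $u_i$ and $r_i\to\infty$. Normalize $I_{u_i}(r_i)=1$, rescale and pass to a limit. We get a harmonic function $u$ on the ball $B_2$ of some $C(Z)$ with $I_u(1)=1$, $I_u(2)\le Q$ and $I_u(1/2)\le1/Q$, where $Q=Q(Z)$. Its expansion gives $I_u(r)=\sum_iw_ir^{2\alpha_i}$, with $w_i\ge0$ and $\sum_i w_i=1$. Therefore
\[
\sum_iw_i\Big(\frac{x_i}Q+\frac Q{x_i}-2\Big)\le0 .
\]
This is impossible because $x_i\neq Q$ for all $i$, and the claim is proved.

Now choose $r_i=2^{m_i}r_0\to\infty$ with $\X_{r_i}\to C(Z)$. On the span of the first $k$ homogeneous harmonic functions of $C(Z)$ we have $I(2)\le x_k(Z)I(1)$, and $x_k(Z)<Q(Z)$. Approximate a basis of this span by harmonic functions on $B_{3r_i}(x_0)$. For large $i$ in a subsequence we obtain $k$-dimensional spaces $W_i$ of harmonic functions on $B_{2r_i}(x_0)$, on which $I_u(2r_i)\le Q(r_i)I_u(r_i)$. Iterating \eqref{eq:three},
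\[
I_u(2^mr_0)\le\bar Q^{\,m}I_u(r_0),\qquad u\in W_i,\quad 0\le m\le m_i+1 .
\]
In particular $I_u(r_0)$ is a positive definite quadratic form on $W_i$. Orthonormal bases for this form subconverge locally uniformly to $k$ linearly independent harmonic functions on $\X$, which satisfy the same bound for all $m$. By the mean value inequality they have polynomial growth.
\end{proof}

\begin{remark}\label{rmk:near1}
As the asymptotic volume ratio of an $n$-manifold with $\Ric\ge0$ tends to $1$, its cross-sections at infinity converge to the unit sphere \cite{CC}. On the sphere $\lambda_{D_l}<\lambda_{D_l+1}$. Hence for every $l$ there is $\eps(n,l)>0$ such that $\AVR>1-\eps(n,l)$ implies $\dim\HH\ge D_l$. \fr
\end{remark}

\section{Exact control of the leading term}\label{sec:steer}

In this section $(h_t)$ is a family as in \eqref{eq:family}. Let $\PP$ be the set of pairs $(t,\phi)$ such that $t\in[0,1]$ and $\phi$ is a nonconstant eigenfunction of $h_t$ with $\|\phi\|_{L^2(\mu)}=1$. We give it the distance $|t-t'|+\|\phi-\phi'\|_{L^2(\mu)}$.

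The eigenvalue is continuous on $\PP$. Indeed, if $(t_i,\phi_i)\to(t,\phi)$ and $\lambda^i$ is the eigenvalue of $\phi_i$, then $\lambda^i\int\phi_i\phi\,\d\mu=-\int\phi_i\Delta_{h_{t_i}}\phi\,\d\mu$ tends to the eigenvalue of $\phi$. By elliptic regularity, $\phi_i\to\phi$ smoothly.

Our goal is the following result.

\begin{theorem}[Control of the leading term]\label{thm:steer}
Let $(t_0,\phi_0)$ and $(t_1,\phi_1)$ be joined by a Lipschitz path in $\PP$. Let $g$ be admissible with end $(q,t_0)$, and let $f$ be a source such that $P_gf$ has leading term $\phi_0$. Then for all $R,\delta>0$ there is a $\delta$-slow modification $g'$ of $g$ beyond $R$, with end $(q',t_1)$ and $q\le q'<q+\delta$, such that $P_{g'}f$ has leading term $\phi_1$.
\end{theorem}

We first study a single annulus inserted in an exact cone, and then we insert it in the given manifold.

\subsection{The model annulus}

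Fix smooth nondecreasing functions $\zeta,\varrho:\R\to[0,1]$ with
\[
\zeta=0\text{ on }(-\infty,0],\quad\zeta=1\text{ on }[4,\infty),\quad\dot\zeta\ge\tfrac15\text{ on }[1,3],\qquad
\varrho=0\text{ on }(-\infty,1],\quad\varrho=1\text{ on }[2,\infty).
\]
Fix also a smooth cut-off $\chi(r)$, equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/2$. A \emph{control} is a smooth family $A=(A_s)$ of symmetric $2$-tensors on $\Sigma$ which vanishes for $s$ outside a compact subset of $(2,3)$.

Given $(t,\phi)\in\PP$, $q\in[1,2)$, $t'\in[0,1]$, $\vartheta\ge0$ and a control $A$, define the \emph{model metric} on $\R^n\setminus\{0\}$ by
\begin{equation}\label{eq:model}
\hat g\coloneqq(q+\vartheta\zeta(s))^2\,\d r^2+r^2\sigma_s,\qquad \sigma_s\coloneqq h_{t+(t'-t)\varrho(s)}\big(e^{A_s^\circ}\,\cdot\,,\,\cdot\big).
\end{equation}
Here $A_s^\circ$ is the trace-free part of the endomorphism $h_{t'}^{-1}A_s$, so that $\sigma_s$ has volume form $\mu$. The model is the cone with parameters $(q,t)$ for $s\le0$, and the cone with parameters $(q+\vartheta,t')$ for $s\ge4$.

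Let $\beta$ be the decay rate of $\phi$ on the first cone, and put
\[
F\coloneqq\Delta_{\hat g}(\chi r^{-\beta}\phi)\ \text{ on }\{r>0\},\qquad W\coloneqq P_{\hat g}F .
\]
The function $F$ is supported in $\{1/4\le r\le1/2\}$ and does not depend on $t',\vartheta,A$. Thus $\chi r^{-\beta}\phi+W$ is the harmonic function of the model which has the singularity $r^{-\beta}\phi$ at the vertex and decays at infinity. Denote by $W(5)\in L^2(\mu)$ the trace of $W$ on $\{s=5\}$. In the unperturbed case
\begin{equation}\label{eq:unpert}
t'=t,\quad\vartheta=0,\quad A=0\qquad\Longrightarrow\qquad W=(1-\chi)r^{-\beta}\phi,\quad W(5)=e^{-5\beta}\phi .
\end{equation}

Let $A$ vary in a finite dimensional space. The coefficients of the Dirichlet form of $\hat g$ depend smoothly, in $L^\infty(\R^n)$, on $(t,q,t',\vartheta,A)$, and $F$ depends continuously on $(t,\phi,q)$. Hence $W\in\dot H^1$ and $W(5)$ depend smoothly on $(t',\vartheta,A)$, with derivatives jointly continuous in all the parameters.

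\begin{lemma}[Controllability]\label{lem:control}
Let $t'=t$ and $\vartheta=0$. Let $E$ be a finite sum of eigenspaces of $h_t$ with positive eigenvalues, and let $\Pi$ be the orthogonal projection of $L^2(\mu)$ onto $E$. Then the differential at $A=0$ of the map $A\mapsto\Pi W(5)$ is onto $E$.
\end{lemma}
\begin{proof}
Let $W'$ be the derivative of $W$ in the direction $A$. Let $\psi$ be an eigenfunction of $h_t$ with eigenvalue $\lambda_\psi>0$ and rates $\alpha_\psi,\beta_\psi$, and put $y(s)\coloneqq\int W'\psi\,\d\mu$. On the support of $A$ we have $W=r^{-\beta}\phi$. Differentiating the weak equation associated with \eqref{eq:energy} gives
\[
-\partial_s\big(e^{(n-2)s}\dot y\big)+q^2\lambda_\psi e^{(n-2)s}y=q^2e^{(n-2-\beta)s}\int_\Sigma\langle A_s^\circ\nabla\phi,\nabla\psi\rangle\,\d\mu .
\]
Since $W'$ has finite energy, $y$ is a multiple of $e^{\alpha_\psi s}$ for $s\le2$ and of $e^{-\beta_\psi s}$ for $s\ge3$. Multiplying by $e^{\alpha_\psi s}$ and integrating, we get
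\[
(\alpha_\psi+\beta_\psi)e^{5\beta_\psi}y(5)=q^2\int_2^3\int_\Sigma e^{(\beta_\psi-\beta)s}\langle A_s^\circ\nabla\phi,\nabla\psi\rangle\,\d\mu\,\d s .
\]

Suppose that the differential is not onto. Then some nonzero element of $E$ is orthogonal to its image. Decompose this element into eigenfunctions. By the formula above, there are nonzero eigenfunctions $\psi_1,\dots,\psi_m$, with distinct positive eigenvalues, such that the trace-free part of
\[
\sum_ie^{\beta_{\psi_i}s}\,\big(\d\phi\otimes\d\psi_i+\d\psi_i\otimes\d\phi\big)
\]
vanishes on $(2,3)\times\Sigma$. The exponentials are linearly independent, so $\d\phi\otimes\d\psi_1+\d\psi_1\otimes\d\phi$ is a multiple of $h_t$ at every point.

For nonzero covectors $\xi,\eta$ in dimension at least two, $\xi\otimes\eta+\eta\otimes\xi$ is not a multiple of the metric. Indeed, if they are independent it has the two distinct eigenvalues $\langle\xi,\eta\rangle\pm|\xi||\eta|$, and otherwise it has rank one. Hence $\d\psi_1=0$ on the nonempty open set $\{\d\phi\ne0\}$. The eigenvalue of $\psi_1$ is positive, so $\psi_1=0$ on this set. By unique continuation \cite{Ar}, $\psi_1\equiv0$, which is a contradiction.
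\end{proof}

\subsection{One step and its iteration}

\begin{prop}[One step]\label{prop:step}
Every point $(t_*,\phi_*,q_*)\in\PP\times[1,2)$ has a neighborhood $\mathcal O$ and a constant $\Lambda>0$ such that, for every $\delta>0$ and all sufficiently small $\eps>0$, the following holds.

Let $(t,\phi,q),(t',\phi',q)\in\mathcal O$ satisfy $|t-t'|+\|\phi-\phi'\|_{L^2}\le\eps$. Let $g$ be admissible with end $(q,t)$, and let $f$ be a source such that $P_gf$ has leading term $\phi$. Then for every $R_0$ there is a $\delta$-slow modification $g'$ of $g$ beyond $R_0$, with end $(q+\Lambda\eps^2,t')$, such that $P_{g'}f$ has leading term $\phi'$.

The required smallness of $\eps$ depends only on $\mathcal O$ and $\delta$.
\end{prop}
\begin{proof}
\emph{Step 1: a finite dimensional equation in the model.} Choose $\Gamma$ larger than the eigenvalue of $\phi_*$ and not in the spectrum of $h_{t_*}$. Let $\Pi_t$ be the spectral projection of $-\Delta_{h_t}$ for the interval $(0,\Gamma)$, and let $E$ be the range of $\Pi_*\coloneqq\Pi_{t_*}$. The projection $\Pi_t$ is continuous near $t_*$. So, if $\mathcal O$ is small, $\Pi_*$ is injective on the range of $\Pi_{t'}$, and this range contains $\phi'$.

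Consider the model \eqref{eq:model} and the map
\[
\Phi(A)\coloneqq\Pi_*\Pi_{t'}\big(W(5)-e^{-5\beta}\phi'\big)\in E .
\]
By Lemma \ref{lem:control} there is a finite dimensional space $\mathcal A$ of controls with the following property: for the parameters $(t,\phi,q)=(t_*,\phi_*,q_*)$, $t'=t_*$, $\vartheta=0$, the differential $T\coloneqq D\Phi(0):\mathcal A\to E$ is an isomorphism. Fix a Euclidean norm on $\mathcal A$. Shrinking $\mathcal O$, we may assume that $\|{\rm Id}-T^{-1}D\Phi(A)\|\le1/2$ whenever $|A|$ and $\vartheta$ are small. By \eqref{eq:unpert} and the smooth dependence on $(t',\vartheta)$, there is $C_1$ such that $|T^{-1}\Phi(0)|\le C_1\eps$ whenever $\vartheta\le\eps$. Therefore, for small $\eps$ and $\vartheta\le\eps$,
\begin{equation}\label{eq:ball}
|A-T^{-1}\Phi(A)|\le3C_1\eps\qquad\text{for all }A\in\mathcal B\coloneqq\{A\in\mathcal A:|A|\le4C_1\eps\}.
\end{equation}

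\emph{Step 2: the curvature.} For $A\in\mathcal B$ the tensor $\dot\sigma_s$ vanishes for $s\notin[1,3]$. It satisfies $\|\dot\sigma_s\|_{C^1}\le C_2\eps$, with $C_2$ independent of $\eps$ and $\vartheta$. Set
\[
\Lambda\coloneqq5C_0C_2^2,\qquad\vartheta\coloneqq\Lambda\eps^2 .
\]
Then $\vartheta\le\eps$ for small $\eps$, and $\vartheta\dot\zeta\ge C_0\|\dot\sigma_s\|^2_{C^1}$ for all $s$. Moreover, since $\mathcal A$ is finite dimensional, $e_j=O(\eps)$ for each fixed $j$. So for small $\eps$ and all $A\in\mathcal B$ the model satisfies \eqref{eq:adm} and $e_{\lceil1/\delta\rceil}<\delta$. From now on $\eps$ is fixed.

\emph{Step 3: inserting the annulus.} Suppose that $g$ is conical for $r\ge r_0$, and take $R>\max(8r_0,R_0)$. For $A\in\mathcal B$ let $g_{R,A}$ be equal to $g$ on $\{r\le R\}$, and to the model with $s$ replaced by $s-\log R$ on $\{r\ge R\}$. By Step 2 it is admissible, it is a $\delta$-slow modification of $g$ beyond $R_0$, and it has end $(q+\vartheta,t')$.

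Multiplying $f$ by a constant, we may assume that the first term of $P\coloneqq P_gf$ in \eqref{eq:expansion} is $r^{-\beta}\phi$. With $\chi_R\coloneqq\chi(\cdot/R)$ we have
\[
P_{g_{R,A}}f=\chi_RP+P_{g_{R,A}}F_R,\qquad F_R\coloneqq f+\Delta_g(\chi_RP),
\]
and $F_R$ is supported in $\{R/4\le r\le R/2\}$. Define
\[
\tilde F_R(x)\coloneqq R^{\beta+2}F_R(Rx),\qquad W_{R,A}(x)\coloneqq R^\beta\big(P_{g_{R,A}}F_R\big)(Rx).
\]
Then $\tilde F_R\to F$ uniformly as $R\to\infty$. The function $W_{R,A}$ is the potential of $\tilde F_R$ for the rescaled metric. This metric equals $\hat g$ on $\{r\ge r_0/R\}$, and it is equivalent to the Euclidean metric with constants independent of $R$ and $A$.

Write $W_A$ for the model potential. Subtract the weak equations of $W_{R,A}$ and $W_A$, and test with their difference. This gives
\[
\|W_{R,A}-W_A\|_{\dot H^1}\le C\|\tilde F_R-F\|_{L^\infty}+C\|\nabla W_A\|_{L^2(\{r\le r_0/R\})} .
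\]
The set $\{W_A:A\in\mathcal B\}$ is compact in $\dot H^1$, so the right hand side tends to $0$ uniformly in $A\in\mathcal B$. Hence the continuous maps
\[
\Phi_R(A)\coloneqq\Pi_*\Pi_{t'}\big(W_{R,A}(5)-e^{-5\beta}\phi'\big)
\]
converge to $\Phi$ uniformly on $\mathcal B$.

\emph{Step 4: conclusion.} By \eqref{eq:ball}, for large $R$ the map $A\mapsto A-T^{-1}\Phi_R(A)$ sends $\mathcal B$ into itself. By Brouwer's theorem it has a fixed point $A$, that is, $\Phi_R(A)=0$. Since $\Pi_*$ is injective on the range of $\Pi_{t'}$, we get
\[
\Pi_{t'}W_{R,A}(5)=e^{-5\beta}\phi' .
\]
Put $g'\coloneqq g_{R,A}$. The sphere $\{r=e^5R\}$ lies in the conical end of $g'$, and $\chi_R=0$ there. So among the terms with $\lambda<\Gamma$ in the expansion \eqref{eq:expansion} of $P_{g'}f$, exactly one is nonzero, and it is a multiple of $\phi'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:steer}]
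We may assume that $q+\delta<2$. Let $\mathcal K\subset\PP$ be the image of the path and let $\ell>0$ be a bound for its length. Cover the compact set $\mathcal K\times[q,q+\delta]$ by finitely many neighborhoods as in Proposition \ref{prop:step}, and let $\bar\Lambda$ be the largest of their constants.

Divide the path into $J$ arcs of length at most $\eps\coloneqq\ell/J$. For large $J$, the two endpoints of each arc, paired with any number in $[q,q+\delta]$, lie in a single neighborhood of the cover. Apply Proposition \ref{prop:step} to the arcs one after the other, each time beyond the previous modification. The first parameter of the end increases in total by at most $J\bar\Lambda\eps^2=\bar\Lambda\ell^2/J$. This is less than $\delta$ for large $J$, so all the steps can be performed. The resulting metric has the required properties.
\end{proof}

\section{From closing gaps to finite dimensionality}\label{sec:real}

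We now prove that the bound of Theorem \ref{thm:gap} is attained.

\begin{theorem}\label{thm:real}
Let $n\ge3$. Let $(\gamma_t)_{t\in[0,1]}$ be a family of metrics on $S^{n-1}$, real analytic jointly in $t$ and in the point. Assume that all the $\gamma_t$ have the same volume, that $\Ric_{\gamma_t}>(n-2)\gamma_t$, and that $\gamma_0$ is a multiple of $g_\Sigma$. Suppose that
\[
k\coloneqq\sup\big\{i\ :\ \lambda_i(\gamma_t)<\lambda_{i+1}(\gamma_t)\text{ for every }t\in[0,1]\big\}
\]
is finite. Then there is a complete smooth metric $g$ on $\R^n$ such that:
\begin{enumerate}
\item[i)] $\Ric_g>0$, $|{\rm Rm}_g|\le C(1+r)^{-2}$, and $g$ is bi-Lipschitz to the Euclidean metric;
\item[ii)] every cross-section at infinity is isometric to some $\gamma_t$;
\item[iii)] $\dim\HH(\R^n,g)=k$.
\end{enumerate}
\end{theorem}

Choose $q_\infty\in(1,2)$ so close to $1$ that the metrics $q_\infty^2\gamma_t$ still have Ricci curvature greater than $n-2$. By Moser's theorem \cite{Moser} there is a smooth family of diffeomorphisms $\Psi_t$, with $\Psi_0={\rm id}$, such that
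\[
h_t\coloneqq\Psi_t^*(q_\infty^2\gamma_t)
\]
satisfies \eqref{eq:family}. We use the notation of the previous sections for this family, and we write $\lambda_i(t)$ for $\lambda_i(h_t)$.

\begin{lemma}[Climbing the spectrum]\label{lem:climb}
Let $i>k$ and let $\phi$ be a unit eigenfunction of $h_0$ with eigenvalue $\lambda_i(0)$. Then $(0,\phi)$ is joined by a Lipschitz path in $\PP$ to some $(0,\psi)$, where $\psi$ has eigenvalue $\lambda_{i+1}(0)$.
\end{lemma}
\begin{proof}
Conjugate $\Delta_{\gamma_t}$ by the square root of the volume density. This gives a self-adjoint analytic family of operators on a fixed $L^2$ space, with fixed domain and compact resolvent. By the Kato--Rellich theorem \cite[Theorem VII.3.9]{Kato}, it has a complete orthonormal system of eigenfunctions which, together with their eigenvalues, are analytic in $t\in[0,1]$. Undoing the conjugation, pulling back by $\Psi_t$ and normalizing, we obtain smooth paths in $\PP$ (we discard the constant eigenfunction). We call them branches.

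Along a branch $|\partial_t\lambda|\le C\lambda$, so only finitely many branches go below a given level. Two analytic eigenvalues either coincide or agree at finitely many values of $t$. Hence for each $m\ge2$ the interval $[0,1]$ splits into finitely many closed subintervals, on each of which $\lambda_m(t)$ is the eigenvalue of a single branch. At a common endpoint the two eigenfunctions lie in the same eigenspace and are equal or orthogonal. In the second case we join them by an arc of a great circle in this eigenspace. So we can follow $\lambda_m(t)$ over $[0,1]$ by a Lipschitz path in $\PP$.

Since $i>k$, there is $t_*$ with $\lambda_i(t_*)=\lambda_{i+1}(t_*)$. The eigenspace of $\lambda_i(0)$ is a space of nonconstant spherical harmonics, so its unit sphere is connected. Rotate $\phi$ in this eigenspace to the starting point of the path which follows $\lambda_i$. Follow $\lambda_i$ up to $t_*$, pass by a rotation to the path which follows $\lambda_{i+1}$, and go back along it to $t=0$.
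\end{proof}

\begin{lemma}[Fast decay]\label{lem:fast}
Let $g$ be admissible with end $(q,0)$, and let $\mathcal F$ be a $k$-dimensional space of sources. For all $R,\delta,m>0$ there are $f\in\mathcal F\setminus\{0\}$ and a $\delta$-slow modification $g'$ of $g$ beyond $R$, with end $(q',0)$ and $q\le q'<q+\delta$, such that
\[
|P_{g'}f|+r|\nabla P_{g'}f|=O(r^{-m})\qquad\text{as }r\to\infty .
\]
\end{lemma}
\begin{proof}
We have $\lambda_k(0)<\lambda_{k+1}(0)$. So the vanishing of all the terms with $\lambda\le\lambda_k(0)$ in \eqref{eq:expansion} amounts to $k-1$ linear conditions on $f$. Choose $f\in\mathcal F\setminus\{0\}$ which satisfies them. If $P_gf$ vanishes for large $r$, take $g'=g$.

Otherwise the leading term has eigenvalue $\lambda_i(0)$ for some $i>k$. Applying Lemma \ref{lem:climb} repeatedly, we join it by a Lipschitz path in $\PP$ to an eigenfunction of $h_0$ with eigenvalue as large as we wish. Theorem \ref{thm:steer} makes this eigenfunction the leading term. Its decay rate $\beta$ exceeds $m$ if the eigenvalue is large enough.
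\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
\emph{Step 1: the induction.} Let $g_0$ be a rotationally symmetric admissible metric with $\dot q>0$ for $0<r<1$ and $q=1$ for $r\ge1$. Put $R_0\coloneqq1/2$ and $q_0\coloneqq1$. Fix a countable set of sources which is dense in the $L^2$ functions on $\{r<1/2\}$ with zero integral. Let $\mathcal F_1,\mathcal F_2,\dots$ be a list of the $k$-dimensional spaces spanned by elements of this set, in which each space appears infinitely often.

For $j\ge1$ we construct an admissible metric $g_j$, a radius $R_j\ge R_{j-1}+1$, a source $f_j\in\mathcal F_j$ with $\|f_j\|_{L^2}=1$, and a function $w_j\in C_c^\infty(\{r<R_j\})$, such that:
\begin{enumerate}
\item[a)] $g_j=g_{j-1}$ on $\{r\le R_{j-1}\}$, and $g_j$ has $\dot q>0$ for $0<r\le R_j$;
\item[b)] $g_j$ has end $(q_j,0)$, with $q_\infty-1/j<q_j<q_\infty$;
\item[c)] $\|f_j+\Delta_{g_j}w_j\|_{L^1(g_j)}<R_j^{-j}$.
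\end{enumerate}

Suppose that $g_{j-1}$ is given. Apply Lemma \ref{lem:fast} to $g_{j-1}$ and $\mathcal F_j$, beyond $R_{j-1}$, with $m=j+n$ and $\delta<\min(1/j,\,q_\infty-q_{j-1})$. This gives $g'$ and $f_j$, which we normalize. For large $R$ the function $f_j+\Delta_{g'}(\chi_RP_{g'}f_j)$ is supported in $\{R/4\le r\le R/2\}$ and is $O(R^{-m-2})$. Its $L^1$ norm is therefore $O(R^{-j-2})$. So c) holds for $g'$, with $R_j$ large and $w_j\coloneqq\chi_{R_j}P_{g'}f_j$.

Next add to the function $q$ of $g'$ a small positive multiple of a smooth function which vanishes for $r\le R_{j-1}$, has positive derivative on $(R_{j-1},R_j+1)$, and is constant afterwards. If the multiple is small enough, this preserves admissibility, the strict inequality c), and the bound $q<q_\infty$. We also choose it so small that $e_j$ changes by less than $1/j$. Now a) holds.

Finally, by a $1/j$-slow modification beyond $R_j$ which only increases $q$, we bring the first parameter of the end into $(q_\infty-1/j,q_\infty)$. This defines $g_j$.

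\emph{Step 2: geometry of the limit.} By a), the metrics $g_j$ converge to a smooth metric $g$ of the form \eqref{eq:metric}, equal to $g_j$ on $\{r\le R_j\}$. It satisfies a) and b) of Definition \ref{def:adm}, with $\dot q>0$ for all $r>0$. Hence it is bi-Lipschitz to the Euclidean metric, it is complete, and $\Ric_g>0$.

By construction $q\to q_\infty$, and $e_i(s)\to0$ as $s\to\infty$ for every $i$. This gives the quadratic curvature decay. It also shows that any sequence of blow-downs subconverges, smoothly away from the origin, to $q_\infty^2\d r^2+r^2h_t$ for some $t$. This is the cone over $q_\infty^{-2}h_t$, which is isometric to $\gamma_t$. So i) and ii) hold, and Theorem \ref{thm:gap} gives $\dim\HH\ge k$.

\emph{Step 3: the upper bound.} Let $u\in\HH(\R^n,g)$. Since $u$ is harmonic and $w_j$ has compact support, c) gives
\begin{equation}\label{eq:orth}
\Big|\int f_ju\,\d{\rm vol}_g\Big|=\Big|\int(f_j+\Delta_gw_j)\,u\,\d{\rm vol}_g\Big|\le R_j^{-j}\sup_{r\le R_j}|u|\longrightarrow0\qquad\text{as }j\to\infty .
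\end{equation}

Suppose that $\dim\HH>k$, and choose $u_1,\dots,u_k\in\HH$ which are linearly independent modulo constants. By unique continuation their restrictions to $\{r<1/2\}$ are also independent modulo constants. By density there is a space $\mathcal F$ in our list on which the map
\[
f\mapsto\Big(\int fu_1\,\d{\rm vol}_g,\dots,\int fu_k\,\d{\rm vol}_g\Big)
\]
is injective. We have $\mathcal F_j=\mathcal F$ for infinitely many $j$, and the corresponding $f_j$ subconverge to a unit vector of $\mathcal F$. By \eqref{eq:orth} this vector is in the kernel of the map, which is a contradiction.
\end{proof}

\section{The Liouville theorem}\label{sec:main}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $v\in(0,1)$ and $L\coloneqq\lfloor v/(1-v)\rfloor$. There is a complete smooth metric $g$ on $\R^n$, bi-Lipschitz to the Euclidean one, with
\[
\Ric_g>0,\qquad\AVR(g)=v,\qquad|{\rm Rm}_g|\le C(1+r)^{-2},\qquad\dim\HH(\R^n,g)\le D_L .
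\]
Its cross-sections at infinity are smooth spheres with sectional curvature greater than $1$. In particular, if $v<1/2$, every harmonic function of polynomial growth on $(\R^n,g)$ is constant.
\end{theorem}

In view of Theorem \ref{thm:real}, what we need is a family of spheres whose gaps close.

\begin{prop}\label{prop:family}
Let $n,v,L$ be as above. There is a real analytic family $(\gamma_t)_{t\in[0,1]}$ of metrics on $S^{n-1}$, with sectional curvature greater than $1$ and volume $v\,{\rm vol}(g_\Sigma)$, such that $\gamma_0$ is a multiple of $g_\Sigma$ and the following holds. For every $l>L$ there is $t$ with $\lambda_{D_l}(\gamma_t)=\lambda_{D_l+1}(\gamma_t)$.
\end{prop}

The family approaches the cross-section of $\R^{n-2}\times C(S^1)$, where the circle has length slightly greater than $2\pi v$. On that cone the $l$-th rotational mode has degree close to $l/v$, while the polynomials of $\R^{n-2}$ keep their degree. The condition $l>L$ says exactly that $l/v>l+1$.

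\subsection{A family of spheres}

Since $L+1>v/(1-v)$, we can fix $v_1$ and $\kappa$ with
\begin{equation}\label{eq:kappa}
v<v_1,\qquad\frac{L+2}{L+1}<\kappa<\frac1{v_1}.
\end{equation}
Write the points of $\Sigma\subset\R^2\times\R^{n-2}$ as $(z,y)$, with $|z|=\sin\theta$, $|y|=\cos\theta$ and $\theta\in[0,\pi/2]$. Let $\vartheta$ now denote the argument of $z$. For $p\in(0,1)$ and $0\le\tau\le T\coloneqq v_1^{-2/p}$, put
\[
\omega\coloneqq(1+\tau\sin^2\theta)^{-p/2},\qquad
\bar\gamma_\tau\coloneqq\d\theta^2+\omega^2\sin^2\theta\,\d\vartheta^2+\cos^2\theta\,g_{S^{n-3}} .
\]
When $n=3$ the last term is absent and $S^{0}=\{\pm1\}$. The family is real analytic on $\Sigma$, because
\[
\bar\gamma_\tau=g_\Sigma-\frac{1-\omega^2}{|z|^2}(z_1\d z_2-z_2\d z_1)^2 .
\]
It is invariant under $O(2)\times O(n-2)$, and its volume form is $\omega$ times the round one. We have $2^{-p/2}v_1\le\omega\le1$ for all $\tau\in[0,T]$. Moreover
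\begin{equation}\label{eq:omega}
\text{at }\tau=T:\qquad\omega\le v_1(\sin\theta)^{-p},\qquad\omega\to v_1\ \text{ pointwise on }\{\theta>0\}\text{ as }p\to0 .
\end{equation}

To compute the curvature, let $a\coloneqq\omega\sin\theta$ and $\xi\coloneqq p\tau\sin^2\theta/(1+\tau\sin^2\theta)$. Then $0\le\xi\le p$ and $\xi'\ge0$, and
\[
\frac{a'}a=(1-\xi)\cot\theta,\qquad-\frac{a''}a=1-\xi+\xi(1-\xi)\cot^2\theta+\xi'\cot\theta .
\]
The curvature operator of this doubly warped product is diagonal, and its eigenvalues are among $-a''/a$, $(a'/a)\tan\theta$ and $1$. Hence
\begin{equation}\label{eq:sec}
\sec\bar\gamma_\tau\ge1-p .
\end{equation}

\subsection{Crossing of eigenvalues}

For $l\ge1$ we use two spaces of complex valued functions on $\Sigma$. Both are preserved by all the Laplacians $\Delta_{\bar\gamma_\tau}$ and by their spectral projections.
\begin{itemize}
\item $\mathcal S_l$ consists of the functions whose dependence on $\vartheta$ is through the factor $e^{il\vartheta}$.
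\item Write $l+1=2J+e$, with $e\in\{0,1\}$. Then $\mathcal Z_l$ consists of the functions $G(\theta)(y_1/|y|)^e$.
\end{itemize}
For the round metric $\bar\gamma_0$, the space $\mathcal S_l$ contains the spherical harmonic $(z_1+iz_2)^l$. The space $\mathcal Z_l$ is spanned by one spherical harmonic of each degree $e,e+2,e+4,\dots$, and exactly $J$ of these have degree at most $l$.

Let $\mu_l$ be the lowest eigenvalue of $\bar\gamma_T$ on $\mathcal S_l$, and let $\nu_l$ be its $(J+1)$-th eigenvalue on $\mathcal Z_l$.

\begin{lemma}\label{lem:cross}
If $p$ is sufficiently small, then for every $l>L$
\[
\nu_l<\kappa l(\kappa l+n-2)\le\mu_l .
\]
\end{lemma}
\begin{proof}
\emph{The lower bound.} Fix $b\in(\kappa v_1,1)$ and let $X\coloneqq(bl/\omega)\cot\theta\,\partial_\theta$. The volume density is $\omega\sin\theta\cos^{n-3}\theta$, so ${\rm div}X=-(n-2)bl/\omega$. Let $u\in\mathcal S_l$ be smooth. It vanishes on $\{z=0\}$, so there are no boundary terms when we expand $\int|\partial_\theta u-X^\theta u|^2\ge0$ and integrate by parts. We get
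\[
\int|\partial_\theta u|^2\ge\int\big(-{\rm div}X-|X|^2\big)|u|^2 .
\]
The derivative in $\vartheta$ contributes $l^2/a^2=(l/\omega)^2(1+\cot^2\theta)$ to the energy. Therefore
\begin{equation}\label{eq:hardy}
\mu_l\ge\inf_\theta\Big[\frac{l^2}{\omega^2}\big(1+(1-b^2)\cot^2\theta\big)+(n-2)\frac{bl}\omega\Big].
\end{equation}
Choose $\theta_0\in(0,\pi/2)$ with $(1-b^2)\cot^2\theta_0\ge\kappa(\kappa+n-2)$. For $\theta\le\theta_0$, since $\omega\le1$, the bracket is at least $l^2\kappa(\kappa+n-2)\ge\kappa l(\kappa l+n-2)$. For $\theta\ge\theta_0$ and small $p$, \eqref{eq:omega} gives $b/\omega\ge\kappa$, and the bracket is again at least $\kappa l(\kappa l+n-2)$. The required smallness of $p$ does not depend on $l$.

\emph{The upper bound for large $l$.} On $\mathcal Z_l$ the Rayleigh quotient is
\[
\frac{\int\big(|G'|^2+e(n-3)|G|^2/\cos^2\theta\big)\rho\,\d\theta}{\int|G|^2\rho\,\d\theta},\qquad\rho\coloneqq\omega\sin\theta\cos^{n-3}\theta .
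\]
Since $\kappa>1$, we can fix $\eta\in(0,\pi/4)$ with $(1-4\eta/\pi)^{-1}<\kappa$. We have $|(\log\omega)'|\le\cot\theta$. So on $[\eta,\pi/2-\eta]$ both $(\log\rho)'$ and the potential term are bounded independently of $p$. Divide this interval into $J+1$ equal parts, and on each of them test with the first Dirichlet eigenfunction of $-\d^2/\d\theta^2$. By the min-max principle,
\[
\nu_l\le(1+o(1))\Big(\frac{\pi(J+1)}{\pi/2-2\eta}\Big)^2=(1+o(1))\,\frac{l^2}{(1-4\eta/\pi)^2}\qquad\text{as }l\to\infty,
\]
uniformly in $p$. Hence there is $l_0$, independent of $p$, such that $\nu_l<\kappa^2l^2$ for $l\ge l_0$.

\emph{The upper bound for $L<l<l_0$.} Test with the $(J+1)$-dimensional space spanned by the round spherical harmonics in $\mathcal Z_l$ of degree at most $l+1$. These functions do not depend on $\vartheta$. So their energy and their $L^2$ norm for $\bar\gamma_T$ are the round ones with weight $\omega$. By \eqref{eq:omega} and dominated convergence,
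\[
\limsup_{p\to0}\nu_l\le(l+1)(l+n-1).
\]
By \eqref{eq:kappa} we have $\kappa l>l+1$ for $l\ge L+1$, so the right hand side is less than $\kappa l(\kappa l+n-2)$. There are finitely many such $l$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:family}]
Fix $p$ so small that Lemma \ref{lem:cross} applies and
\[
(1-p)\big(2^{-p/2}v_1/v\big)^{2/(n-1)}>1 .
\]
Let $\gamma_t$ be the multiple of $\bar\gamma_{tT}$ which has volume $v\,{\rm vol}(g_\Sigma)$. This family is real analytic. Since $\omega\ge2^{-p/2}v_1$, the bound \eqref{eq:sec} gives $\sec\gamma_t>1$.

Let $l>L$, and suppose that $\lambda_{D_l}(\bar\gamma_\tau)<\lambda_{D_l+1}(\bar\gamma_\tau)$ for all $\tau\in[0,T]$. Then the spectral projection onto the first $D_l$ eigenvalues is continuous in $\tau$. So the ranks of its restrictions to $\mathcal S_l$ and to $\mathcal Z_l$ are constant. At $\tau=0$ it is the projection onto the spherical harmonics of degree at most $l$, so these ranks are at least $1$ and exactly $J$, respectively. At $\tau=T$ we deduce
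\[
\mu_l\le\lambda_{D_l}(\bar\gamma_T)<\lambda_{D_l+1}(\bar\gamma_T)\le\nu_l ,
\]
which contradicts Lemma \ref{lem:cross}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the family of Proposition \ref{prop:family}. At $t=0$ the only open gaps are those of index $D_l$, with $l\ge0$. Those with $l>L$ close for some $t$. So the number $k$ in Theorem \ref{thm:real} is at most $D_L$, and that theorem provides the metric $g$. Its cross-sections at infinity have volume $v\,{\rm vol}(g_\Sigma)$, so $\AVR(g)=v$. If $v<1/2$, then $L=0$ and $D_L=1$.
\end{proof}

\begin{remark}\label{rmk:radial}
The metric $g=q^2\d r^2+r^2\sigma_s$ of Theorem \ref{thm:main} and the rotationally symmetric metric $\bar g=q^2\d r^2+r^2h_0$ have the same volume form. They also have the same gradient and the same Laplacian on radial functions. Hence they have the same Green function with pole at the origin, the same electrostatic potentials of the balls centered there, and the same associated monotone quantities of \cite{C,AFM,GV}. Yet $\bar g$ has positive sectional curvature by \eqref{eq:rotsym}. It has a unique tangent cone at infinity, so $\HH(\R^n,\bar g)$ is infinite dimensional by Theorem \ref{thm:gap}. \fr
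\end{remark}

\end{document}
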